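\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\begin{document}

\begin{center}
{\Large Analytically integrable exact magnetic geodesic flows on 2-torus: rigidity via Hele-Shaw flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
\noindent{\sc Abstract.} We find all analytically integrable geodesic flows in a non-zero exact magnetic field on closed oriented surfaces of positive genus. The surface must be a 2-torus, and the metric and the field must depend on one variable, so that there is an integral linear in momenta. This confirms, for exact fields and arbitrary analytic integrals, a guess of Agapov, Bialy and Mironov which was known for polynomial integrals. It suffices that the integral exist near the zero section, or only as a formal power series in momenta. If zero is a regular value of the field, we prove more: apart from the same example, no sufficiently low energy level carries a non-constant analytic integral. The proofs restrict the integral to complex momenta of zero energy, where it becomes a holomorphic function.
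\end{quote}

\section{\large Introduction and main results}

Consider a charged particle on a closed connected oriented surface $M$ with a Riemannian metric and a magnetic 2-form $\omega$. In conformal coordinates $ds^2=\Lambda(dx^2+dy^2)$, $\omega=\Omega\,dx\wedge dy$, its motion is the Hamiltonian flow of $H=(p_1^2+p_2^2)/2\Lambda$ for the bracket
$$
\{F,G\}=F_xG_{p_1}-F_{p_1}G_x+F_yG_{p_2}-F_{p_2}G_y+\Omega\,(F_{p_1}G_{p_2}-F_{p_2}G_{p_1}).
$$
This is the magnetic geodesic flow. The function $B=\Omega/\Lambda$ is the field strength, and the field is \emph{exact} if $\int_M\omega=0$. Throughout the paper the metric and the field are real analytic. We ask when there is a first integral $F$, $\{F,H\}=0$, functionally independent of $H$.

\begin{example}
On a 2-torus take periodic functions $\Lambda(y)>0$ and $u(y)$, and put
$$
ds^2=\Lambda(y)(dx^2+dy^2),\qquad \omega=-u'(y)\,dx\wedge dy .
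$$
Then $F_1=p_1+u(y)$ is a first integral.
\end{example}

Agapov, Bialy and Mironov \cite{ABM} suggested that there are no other integrable flows with non-zero field on the 2-torus, and proved this for integrals quadratic in momenta (see also \cite{T}). Agapov and Valyuzhenich \cite{AV} (see also \cite{AVS}) proved it for polynomial integrals of any degree with analytic coefficients. They need the integral on finitely many energy levels, whose number grows with the degree. For genus greater than one, the theorem of Kozlov \cite{K} and its magnetic version by Bolotin \cite{Bol} exclude analytic integrals at high energies, but not at low ones.

Without a field, each homogeneous part of an integral analytic in momenta is again an integral, so it is enough to study polynomials. A magnetic field couples neighbouring degrees, and this reduction fails. The arguments for polynomials start from the leading coefficient, and a power series has none.

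A \emph{formal integral} is a series $F=\sum F^{(n)}$ with $\{F,H\}=0$, where $F^{(n)}$ is a real homogeneous polynomial of degree $n$ in momenta with analytic coefficients on $M$. We call it trivial if it is a power series in $H$ with constant coefficients. An analytic integral which is defined near the zero section and is independent of $H$ has a non-trivial formal integral as its Taylor series. Our main result is the following.

\begin{theorem}
Let $M$ have genus at least one, and let the field be exact and not identically zero. Suppose that the magnetic geodesic flow has an analytic first integral independent of $H$ near the zero section of $T^*M$, or, more generally, a non-trivial formal integral. Then $M$ is a 2-torus and the system has the form of Example 1. Moreover, every formal integral commutes with $F_1$.
\end{theorem}

A non-trivial polynomial integral on the torus forces the field to be exact (Section 2). So Theorem 1 contains the classification of polynomial integrals on all energy levels.

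Integrability on one energy level is a much weaker condition. The examples of \cite{DGRW} and \cite{ABM} have a quadratic integral on one level and are not of the form of Example 1. We show that this cannot happen at low energies, even for integrals which are merely analytic on the level.

\begin{theorem}
Let $M$ have genus at least one, let the field be exact, and let zero be a regular value of $B$. If the system is not of the form of Example 1, then there is $E_0>0$ such that, for every $E\in(0,E_0)$, all analytic first integrals on the level $\{H=E\}$ are constant.
\end{theorem}

Exactness cannot simply be omitted. For a constant field on a hyperbolic surface, slow trajectories are circles, and any analytic function of the centre is an integral near the zero section. For any non-constant $B$ without zeros, the adiabatic invariant $H/B+\dots$ is a non-trivial formal integral \cite{Kr}. We do not decide whether a non-exact field on the torus can be analytically integrable without a symmetry.

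The proofs go as follows. Write $\Omega=\Delta h$. The restriction of an integral to complex momenta with $H=0$ is a holomorphic function near the graph of $-4i\,\partial h$ in the holomorphic cotangent bundle of $M$. A double obstacle problem, which is a weak Hele-Shaw flow issuing from the zero set of the field, deforms this graph into the zero section through surfaces which are holomorphic wherever they have moved. We continue the function along this family, and near the zero section there are very few holomorphic functions. This gives Theorem 1. For Theorem 2 we show that integrability on a sequence of low levels produces a formal integral along each zero curve of $B$. It follows that the level curves of $B$ have the conserved moments of a Hele-Shaw flow, and this is incompatible with singular level curves.

Several ingredients have predecessors. For polynomials, the equations of Lemma 1 appear in \cite[Lemma 3]{AV}. Integrals are treated as holomorphic functions in the twistor theory of magnetic flows \cite{BP}. The relation between Hele-Shaw flow and holomorphic discs is due to Ross and Witt Nystr\"om \cite{RW}, and the moments go back to Richardson \cite{R}. Continuation along a family of graphs is in the spirit of Chirka's version of the Hartogs lemma (see \cite{CR}). The slow-fast picture near a zero curve is familiar from current sheets \cite{BZ}, and Lemma 6(a) is an instance of the Petrov decomposition \cite{G}.

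\section{\large Complex momenta of zero energy}

Put $z=x+iy$ and $\eta=p_1-ip_2$, so that $p_1dx+p_2dy={\rm Re}\,(\eta\,dz)$ and $H=\eta\bar\eta/2\Lambda$. The equations of motion are $\Lambda\dot z=\bar\eta$, $\Lambda\dot\eta=\eta\bar\eta\Lambda_z/\Lambda+i\Omega\eta$. Hence $\{F,H\}=0$ reads
$$
\bar\eta F_z+\eta F_{\bar z}+\Big(\eta\bar\eta\frac{\Lambda_z}{\Lambda}+i\Omega\eta\Big)F_\eta+\Big(\eta\bar\eta\frac{\Lambda_{\bar z}}{\Lambda}-i\Omega\bar\eta\Big)F_{\bar\eta}=0. \eqno(1)
$$
Write a formal integral as $F=\sum F_{jk}\eta^j\bar\eta^k$, where $F_{kj}=\overline{F_{jk}}$. Its restriction to the complex momenta $\bar\eta=0$ is
$$
f(z,\eta)=\sum_{n\ge0}F_{n0}(z)\,\eta^n .
$$

\begin{lemma}
We have
$$
f_{\bar z}+i\Omega f_\eta=0, \eqno(2)
$$
$$
(\Lambda F_{10})_z+(\Lambda F_{01})_{\bar z}=0, \eqno(3)
$$
and $dF_{00}\wedge dB=0$.
\end{lemma}

\begin{proof}
Equation (2) is (1) at $\bar\eta=0$, and (3) comes from the coefficient of $\eta\bar\eta$ in (1). By (2) at $\eta=0$ and its conjugate, $dF_{00}=B\,\vartheta$, where $\vartheta=i\Lambda(F_{01}dz-F_{10}d\bar z)$. By (3) the form $\vartheta$ is closed, so $dB\wedge\vartheta=0$.
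\end{proof}

If $f$ equals a constant $c$, then $c$ is real and $F-c$ is divisible by both $\eta$ and $\bar\eta$. So $F=c+HF'$, where $F'$ is again a formal integral. For non-trivial $F$ this step cannot be repeated indefinitely. Thus \emph{if there is a non-trivial formal integral, there is one with non-constant $f$}.

If such an $f$ on the torus is a polynomial of degree $n$, then by (2) $F_{n0}$ is a non-zero constant, $n\geq1$, and $(F_{n-1,0})_{\bar z}=-in\Omega F_{n0}$. Hence the field is exact, as claimed in the Introduction.

From now on the field is exact and non-zero, and the genus is at least one. There is a non-constant real analytic function $h$ on $M$ with $h_{xx}+h_{yy}=\Omega$ in every conformal chart. Put
$$
a=-4ih_z,\qquad\mbox{so that}\qquad a_{\bar z}=-i\Omega. \eqno(4)
$$
The form $a\,dz$ is a section of the holomorphic cotangent bundle of $M$, whose points we write as $\zeta\,dz$. We measure tensors by a fixed conformal metric of constant non-positive curvature. For a continuous section $\sigma$ let $U(\sigma,r)$ be the tube $\{|\zeta-\sigma(z)|<r\}$.

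\begin{lemma}
For every formal integral and small $r>0$, the series $\Phi(z,\zeta)=f(z,\zeta-a(z))$ converges to a bounded holomorphic function on $U(a,r)$.
\end{lemma}

\begin{proof}
We use the following theorem \cite{EH}. If $\Psi:(\mathbb C^n,0)\to(\mathbb C^n,0)$ is a holomorphic germ whose Jacobian is not identically zero, and $A$ is a formal power series such that $A\circ\Psi$ converges, then $A$ converges.

Fix $z_0$ and regard $z,\bar z$ as independent variables. By (2) and (4), the formal power series $f(z,\bar z,\zeta-a(z,\bar z))$ centred at $(z_0,\bar z_0,a(z_0))$ does not depend on $\bar z$. Call it $\Phi(z,\zeta)$. The series $\Phi(z,a(z,\bar z))=F_{00}$ converges, and the map $(z,\bar z)\mapsto(z,a)$ has Jacobian $-i\Omega\not\equiv0$. So $\Phi$ converges. We have $\partial_\zeta^n\Phi(z,a(z))=n!\,F_{n0}(z)$ near $z_0$, because both sides are analytic and have the same Taylor series. Thus $\sum F_{n0}(z)(\zeta-a(z))^n$ converges to a holomorphic function near each point of the graph of $a$, and this graph is compact.
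\end{proof}

\section{\large The proof of Theorem 1}

Let $t_*=\max h-\min h>0$.

\begin{lemma}
There is a family of functions $v_t$, $0\le t\le t_*$, continuous in the norm of $C^1(M)$, with the following properties:

{\rm(a)} $0\le v_t\le t$, $v_0=0$, and $v_{t_*}=h-\min h$;

{\rm(b)} $h-v_t$ is harmonic on the open set $D_t=\{0<v_t<t\}$;

{\rm(c)} the sets $K_t=M\setminus D_t$ are non-empty, and $K_t\subset K_s$ for $s<t$.
\end{lemma}

\begin{proof}
Let $v_t$ minimize $\mathcal E(v)=\frac12\int_M|d(v-h)|^2$ among all $v\in H^1(M)$ with $0\le v\le t$.

We first recall why there is a regular minimizer. Let $L=\max|\Delta h|$. Take a smooth non-decreasing function $\psi_\delta$ which vanishes on $[0,t]$, equals $-L-1$ on $(-\infty,-\delta]$ and equals $L+1$ on $[t+\delta,\infty)$. The coercive convex functional $\mathcal E(v)+\int_M\int_0^v\psi_\delta$ has a smooth minimizer $v$, and $\Delta v=\Delta h+\psi_\delta(v)$. Looking at the maximum and the minimum of $v$, we get $-\delta<v<t+\delta$. Also $|\Delta v|\le2L+1$, so $v$ is bounded in $C^{1,1/2}$ uniformly in $\delta\le1$ and $t$. A limit as $\delta\to0$ is a minimizer for the constrained problem and satisfies the same bound.

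By convexity, two minimizers differ by a constant. If the oscillation of a minimizer $v$ were less than $t$, then a shift of $v$ would not touch the constraints. Then $v-h$ would be harmonic on $M$, hence constant, which is impossible for $t\le t_*$. So $\min v_t=0$, $\max v_t=t$, and $v_t$ is unique. This gives (a), (b) and $K_t\ne\emptyset$.

For any $v,w$ we have $\mathcal E(\min(v,w))+\mathcal E(\max(v,w))=\mathcal E(v)+\mathcal E(w)$. Let $s<t$. The function $\min(v_s,v_t)$ is admissible for $s$, and $\max(v_s,v_t)$ is admissible for $t$. So both are minimizers, and $v_s\le v_t$ by uniqueness. The same argument for $v_s-s$ and $v_t-t$ gives $v_t-t\le v_s-s$. Thus
$$
0\le v_t-v_s\le t-s .
$$
Hence $v_t=0$ implies $v_s=0$, and $v_t=t$ implies $v_s=s$, which proves (c). These inequalities and the uniform $C^{1,1/2}$ bound also give continuity in $C^1$.
\end{proof}

\begin{lemma}
Let $\Phi$ be a bounded holomorphic function on $U(a,r)$. If the genus is greater than one, then $\Phi$ is constant. If $M$ is a torus with the global coordinate $z$, then $\Phi_z=0$.
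\end{lemma}

\begin{proof}
Put $\sigma_t=-4i(h-v_t)_z$. This section is holomorphic on $D_t$. It equals $a$ on $K_t$, since points of $K_t$ are extrema of $v_t$. Moreover $\sigma_0=a$ and $\sigma_{t_*}=0$. Consider the following statement.

\smallskip
$(*_t)$ There is a holomorphic function $\Phi_t$ on $U(\sigma_t,r)$ which has the same germ as $\Phi$ at $(z,a(z))$ for every $z\in K_t$.
\smallskip

It holds for $t=0$. Assume $(*_s)$, and let $t>s$ satisfy $\max|\sigma_t-\sigma_s|<r/2$. Then $\Phi_s$ is holomorphic on $U(\sigma_t,r/2)$. Consider its Taylor coefficients
$$
c_n(z)=\frac1{n!}\,\partial_\zeta^n\Phi_s(z,\sigma_t(z)).
$$
Each $c_n$ is a continuous section of the $n$-th power of the holomorphic tangent bundle, and it is holomorphic on $D_t$. Over $K_t\subset K_s$ the germs of $\Phi_s$ and $\Phi$ agree, so there $|c_n|\le r^{-n}\sup|\Phi|$ by the Cauchy inequalities. Since the curvature is non-positive, $|c_n|^2$ is subharmonic on $D_t$. By the maximum principle the same bound holds on all of $M$.

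Therefore $\Phi_t=\sum c_n(z)(\zeta-\sigma_t(z))^n$ is continuous on $U(\sigma_t,r)$, holomorphic in $\zeta$, and equal to $\Phi_s$ on $U(\sigma_t,r/2)$. It is holomorphic in $z$ as well. Indeed, for $z$ near a given $z_0$, expand it in powers of $\zeta-\sigma_t(z_0)$. The coefficients are those of $\Phi_s$, so they are holomorphic in $z$, and the series converges uniformly near any given point of the fibre of $U(\sigma_t,r)$ over $z_0$. This proves $(*_t)$.

After finitely many steps we obtain $(*_{t_*})$. The function $\Phi_{t_*}=\sum c_n(z)\zeta^n$ is holomorphic near the zero section, so now the $c_n$ are holomorphic on all of $M$. For genus greater than one, $c_n=0$ for $n\ge1$ and $c_0$ is constant. On the torus all $c_n$ are constant. Since $K_{t_*}\neq\emptyset$, the assertion holds for $\Phi$ near one point, and hence on the connected set $U(a,r)$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
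Take a formal integral with non-constant $f$, and the function $\Phi$ of Lemma 2. By Lemma 4, $M$ is a torus, and near every point of the graph of $a$ we have $\Phi=G(\zeta)$, where $G$ is holomorphic and non-constant.

The function $G(a(z))=F_{00}(z)$ is real. So the map $a:M\to\mathbb C$ is nowhere a local diffeomorphism, which by (4) means
$$
h_{xx}h_{yy}-h_{xy}^2\equiv0 .
$$
By the theorem of Hartman and Nirenberg \cite{HN}, the graph of a $C^2$ solution of this equation on the whole plane is a cylinder. Since $h$ is bounded, the rulings are horizontal. After a rotation, $h=h(y)$. Put $u=-h'$. Then $a=2u(y)$ and $\Omega=-u'(y)$.

Near a point where $u'\neq0$, the function $G$ is real on a real interval. So $F_{10}=F_{01}=G'(2u(y))$, and (3) becomes
$$
G'(2u(y))\,\Lambda_x=0 .
$$
The first factor has isolated zeros in $y$. Hence $\Lambda_x=0$ on an open set, and therefore everywhere. We have arrived at Example 1.

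Finally, let $F$ be any formal integral. Then $\{F,F_1\}=F_x$ is a formal integral too. If it is non-zero, write it as $H^k\tilde F$, where $\tilde F$ has a non-zero restriction $\tilde f$ to $\bar\eta=0$. By Lemmas 2 and 4, $\tilde f$ is locally a function of $\eta+2u(y)$, so it does not depend on $x$. But the lines $y={\rm const}$ are closed, since $h(y)$ is non-constant, and $\tilde F=F_x/H^k$ has zero mean along them. So $\tilde f=0$, a contradiction.
\end{proof}

\section{\large Analytic integrals on one energy level}

In this section we prove Theorem 2. We assume that zero is a regular value of $B$, and that for a sequence $E_n\to0$ the level $\{H=E_n\}$ carries a non-constant analytic integral. We have to arrive at Example 1.

\medskip
{\bf The flow near a zero curve.} Let $\Gamma$ be a component of $\{B=0\}$. Extending its arclength parameter holomorphically, we get a coordinate $z=x+iy$ near $\Gamma$, periodic in $x$, in which
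$$
\Gamma=\{y=0\},\qquad\Lambda(x,0)=1,\qquad\Omega=-2b(x)y+O(y^2).
$$
Replacing $z$ by $-z$ if necessary, we have $b>0$. On the level $H=\ve^4/2$ put
$$
y=\ve Y,\qquad p_1=\ve^2\sqrt\Lambda\cos\vp,\qquad p_2=\ve^2\sqrt\Lambda\sin\vp .
$$
The Hamiltonian vector field multiplied by $\sqrt\Lambda/\ve$ becomes
$$
V=\ve\cos\vp\,\partial_x+\sin\vp\,\partial_Y+\Big(\ve\,\frac{\Lambda_y\cos\vp-\Lambda_x\sin\vp}{2\Lambda}-\frac{\Omega}{\ve\sqrt\Lambda}\Big)\partial_\vp=\sum_{k\ge0}\ve^kV_k ,
$$
where, for some functions $\kappa(x)$ and $c(x)$,
$$
V_0=\sin\vp\,\partial_Y+2bY\partial_\vp,\qquad V_1=\cos\vp\,\partial_x+(\kappa\cos\vp+cY^2)\partial_\vp .
$$
For each $x$ the field $V_0$ is a pendulum with the integral $I=\cos\vp+bY^2$. The set $S=\{I=1\}$ consists of the circle of saddles $Y=\vp=0$ and two families of homoclinic loops, with $Y>0$ and $Y<0$.

For a function $w$ defined near $S$, we write $w\equiv0$ if $w$ is of class $C^\rho$ and vanishes on $S$ to order $\rho$. The order $\rho$ may drop from line to line. Each statement below needs only finitely many steps, so $\rho$ stays as large as we please if it is large enough at the start.

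\begin{lemma}
For any $k$ and arbitrarily large $\rho$, there are $C^\rho$ functions $N_0,\dots,N_k$ near $S$ such that $N_0$ vanishes on $S$, $dN_0\ne0$ at the smooth points of $S$, and
$$
V_0N_j+V_1N_{j-1}+\dots+V_jN_0\equiv0,\qquad j=0,\dots,k. \eqno(5)
$$
\end{lemma}

\begin{proof}
\emph{Step 1: a normal form.} Near the saddles replace $\vp$ by $P=\sqrt\Lambda\sin\vp$. The field $V/\cos\vp$ takes the form
$$
x'=\ve,\quad Y'=\mathcal H_P,\quad P'=-\mathcal H_Y,\qquad
\mathcal H=-\sqrt{\Lambda(x,\ve Y)-P^2}+\frac1{\ve^2}\int_0^{\ve Y}\!\Omega\,dy ,
$$
and $\mathcal H=-I$ for $\ve=0$. By Fenichel's theorem \cite{F}, for small $\ve\geq0$ the circle of saddles persists, together with local unstable and stable manifolds $W^u,W^s$ whose size does not depend on $\ve$. They have any prescribed finite smoothness, jointly in $\ve$. For $\ve>0$ the circle is a hyperbolic closed orbit.

Choose canonical coordinates $(q,p)$, depending on $(x,\ve)$, in which $W^u=\{p=0\}$ and $W^s=\{q=0\}$. Up to a function of $(x,\ve)$, the new Hamiltonian has the form
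$$
\sum_{1\le j<l}\lambda_j(x,\ve)(qp)^j+(qp)^l\,G(x,q,p,\ve) \eqno(6)
$$
with $l=1$ and $G>0$. To pass from $l$ to $l+1$, we make $G$ independent of $q,p$ on the cross $qp=0$. Let $\chi^u(x,q,\ve)$ be the function on $W^u$ which vanishes at $q=0$ and whose derivative along the flow is $G(x,0,0,\ve)-G(x,q,0,\ve)$. It is given by an integral over the negative half-orbit. Along this half-orbit $x$ moves linearly, while $q$ decays exponentially, together with its derivatives in the initial data and in $\ve$. So $\chi^u$ is smooth up to $\ve=0$, with a bounded loss of derivatives. Define $\chi^s$ on $W^s$ in the same way. For $l=1$, the substitution $q\mapsto qe^{\chi^u}$ linearizes the flow on $W^u$. We lift it to a canonical change and then do the same on $W^s$. For $l\ge2$ we use the time-one map of the Hamiltonian $\pm(qp)^l(\chi^u+\chi^s)$.

Thus we reach (6) with $l$ as large as we like. The function $N=qp$ has any prescribed smoothness in $(x,Y,\vp,\ve)$, and $VN$ is divisible by $N^l$.

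\emph{Step 2: matching along the loops.} For each family of loops take a cross-section of the outgoing branch of $W^u$ and a cross-section of the incoming branch of $W^s$. These are annuli with coordinates $(x,N)$. Let $\mathcal T$ be the map from the first to the second along the flow. We claim that
$$
N\circ\mathcal T=N+O(N^\rho)\qquad\mbox{for }\ve=\ve_n=(2E_n)^{1/4},\ n\mbox{ large}. \eqno(7)
$$

Fix such an $\ve$, and let $F$ be a non-constant analytic integral on the level. By Moser's theorem \cite{M}, an analytic area-preserving map has a convergent Birkhoff normal form at a hyperbolic fixed point. So near the closed orbit there is an analytic integral $\tilde N$ which is a product of local equations of $W^u$ and $W^s$, and $F=\Theta(\tilde N)$ with $\Theta$ analytic and non-constant. The flow extends $\tilde N$ and this identity to a neighbourhood of $W^u\cup W^s$.

Suppose that $N-\psi(\tilde N)=\tilde N^jw$, where $\psi$ is a polynomial and $j<l$. Then $Vw=0$ on $W^u\cup W^s$, so $w$ is constant on this set, and $j$ can be increased by changing $\psi$. Hence $N=\psi(\tilde N)+O(\tilde N^\rho)$ with $\psi(0)=0$ and $\psi'(0)\ne0$.

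On the energy level, $V$ spans the kernel of an exact 2-form $d\alpha$. This form vanishes on invariant surfaces and is an area form on cross-sections. In the second section consider the closed curves $\{N=0\}$ and $\mathcal T\{N=0\}$. The integral of $\alpha$ over each of them equals its integral over the closed orbit. So the curves intersect. The second curve lies in the set $\{F=\Theta(0)\}$, and near the first curve this set coincides with the first curve. Therefore the two curves are equal.

Near them $\Theta(\tilde N\circ\mathcal T)=\Theta(\tilde N)$. Also, $\mathcal T$ preserves the sign of $\tilde N$, by continuity from $\ve=0$. Since $\Theta$ is injective on each side of $0$, we get $\tilde N\circ\mathcal T=\tilde N$, and (7) follows.

\emph{Step 3: expansion in $\ve$.} Extend $N$ from the first section along the loops as a function constant on trajectories. Near the first section the extension differs from $N$ by $O(N^\rho)$ for all $\ve$. By (7), the same is true near the second section for $\ve=\ve_n$. As $\ve_n\to0$, the derivatives of this difference in $N$ at $N=0$ vanish at $\ve=0$ to high order. So the Taylor coefficients of the two functions at $\ve^0,\dots,\ve^k$ are congruent on the overlaps. Gluing them by a partition of unity, we obtain $N_0,\dots,N_k$.
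\end{proof}

Give $Y$ weight 1, and give $\cos\vp$ and $\sin\vp$ weight 2. Let $\mathcal P_n$ be the space of weighted homogeneous polynomials of weight $n$ in these three variables, with analytic periodic coefficients depending on $x$. We regard them as functions of $(x,Y,\vp)$, so that $\mathcal P_n\subset\mathcal P_{n+4}$. We have $I\in\mathcal P_2$ and $V_k\mathcal P_n\subset\mathcal P_{n+k+1}$.

\begin{lemma}
{\rm(a)} Every $R\in\mathcal P_n$ can be written as
$$
R=V_0Q+R_0+R_1\cos\vp+R_2Y ,
$$
where $Q\in\mathcal P_{n-1}$, and $R_0\in\mathcal P_n$, $R_1\in\mathcal P_{n-2}$, $R_2\in\mathcal P_{n-1}$ are polynomials in $I$ with coefficients depending on $x$.

{\rm(b)} If $V_0w\equiv0$, then $w\equiv\chi(x,I)$, where $\chi$ is a polynomial in $I$.

{\rm(c)} If $R_0+R_1\cos\vp+R_2Y\equiv V_0w$, where the $R_i$ are functions of $(x,I)$, then all $R_i\equiv0$.
\end{lemma}

\begin{proof}
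(a) Using $\sin^2\vp=1-\cos^2\vp$ and $\cos\vp=I-bY^2$, we write $R$ through monomials $Y^iI^j$ and $Y^iI^j\sin\vp$ which belong to $\mathcal P_n$. The latter equal $V_0(Y^{i+1}I^j)/(i+1)$. The identity
$$
V_0(Y^i\sin\vp)=-(i+2)b^2Y^{i+3}+(2i+2)bIY^{i+1}+i(1-I^2)Y^{i-1}
$$
reduces the former to $i\le2$. Finally, $bY^2=I-\cos\vp$.

(b) For each $x$, the function $w$ is constant on the two loops, since they start at the saddle. So $w=w_0(x)+(I-1)w_1$ with $V_0w_1\equiv0$, and we repeat the argument.

(c) For $I>1$ the pendulum has two closed orbits, with $Y>0$ and $Y<0$. The integrals $T=\oint dt$ and $C=\oint\cos\vp\,dt$ are the same for both, and $\oint Y\,dt=\pm\pi/b$. Integrating the congruence over these orbits, we see that $R_2$ and $R_0T+R_1C$ vanish to high order as $I\downarrow1$. In this limit $T$ grows like $|\log(I-1)|$, and $T-C$ tends to some $C_*>0$. If $R_i=\alpha_i(I-1)^j+O((I-1)^{j+1})$ for $i=0,1$, then
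$$
R_0T+R_1C=(I-1)^j\big((\alpha_0+\alpha_1)T-\alpha_1C_*+o(1)\big).
$$
Hence $\alpha_0=\alpha_1=0$, and we proceed by induction on $j$.
\end{proof}

\begin{lemma}
The function $b$ is constant. There is a formal power series $F$ in $y,p_1,p_2$, with analytic periodic coefficients depending on $x$, such that $\{F,H\}=0$ and $F=p_1+by^2+\dots$, where the dots have higher weight ($y$ has weight 1 and the momenta have weight 2).
\end{lemma}

\begin{proof}
Take $\mathcal N=\sum\ve^jN_j$ from Lemma 5. Relations (5) survive if $\mathcal N$ is replaced by a polynomial in $\mathcal N$ and $\ve$ with constant coefficients. We call this a renormalization.

By Lemma 6(b), $N_0\equiv n(x,I)$, with $n(x,1)=0$ and $n_I(x,1)\ne0$. Relation (5) for $j=1$ gives
$$
-V_0N_1\equiv n_x\cos\vp+n_I\big(b'Y^2\cos\vp-(\kappa\cos\vp+cY^2)\sin\vp\big).
$$
Integrate over the closed orbit with $Y>0$ and let $I\downarrow1$. The term with $\sin\vp$ integrates to zero, and $n_xC\to0$. The limit of $\oint Y^2\cos\vp\,dt$ is a positive multiple of $\int_0^{2\pi}\sin\frac\vp2\cos\vp\,d\vp=-\frac43$. Hence $b'=0$.

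Put $J^*=\kappa IY+\frac13(c-\kappa b)Y^3\in\mathcal P_3$. For any function $\chi(x,I)$ we now have
$$
V_1\chi=\chi_x\cos\vp-V_0(\chi_IJ^*). \eqno(8)
$$
So Lemma 6(c) gives $n_x\equiv0$, and after a renormalization $N_0\equiv I$.

We construct $J_j\in\mathcal P_{j+2}$ such that $V\big(\sum\ve^jJ_j\big)=0$ as a series in $\ve$, starting with $J_0=I$ and $J_1=J^*$. The construction is algebraic and does not involve $\rho$. The functions $N_j$ serve only to show that it can always be continued.

Suppose that $J_0,\dots,J_k$ solve the equations up to order $\ve^k$, and that $N_j\equiv J_j$ for $j<k$. Then $V_0(N_k-J_k)\equiv0$, so $N_k\equiv J_k+\chi(x,I)$. Apply Lemma 6(a) to
$$
R=V_1J_k+\dots+V_{k+1}J_0\in\mathcal P_{k+4}.
$$
By (5) for $j=k+1$, we have $V_0N_{k+1}+V_1\chi+R\equiv0$. By (8) and Lemma 6(c),
$$
R_0\equiv0,\qquad R_2\equiv0,\qquad R_1+\chi_x\equiv0 .
$$
The $R_i$ are fixed polynomials in $I$, and $\rho$ is arbitrarily large. Therefore $R_0=R_2=0$ and $\oint R_1\,dx=0$ exactly. So $\chi^1=-\int_0^xR_1\,dx$ belongs to $\mathcal P_{k+2}$, and $\chi-\chi^1\equiv\chi^0(I)$ for a polynomial $\chi^0$ with constant coefficients.

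Replace $J_k$ by $J_k+\chi^1$, and $\mathcal N$ by $\mathcal N-\ve^k\chi^0(\mathcal N)$. Now $N_k\equiv J_k$, and by (8) the new $R$ equals $V_0(Q-\chi^1_IJ^*)$. Putting $J_{k+1}=\chi^1_IJ^*-Q\in\mathcal P_{k+3}$ completes the induction step.

By homogeneity, $\ve^{j+2}J_j(x,Y,\cos\vp,\sin\vp)=J_j(x,y,p_1/\sqrt\Lambda,p_2/\sqrt\Lambda)$. The sum of these expressions is the required series $F$.
\end{proof}

{\bf Moments of the level curves.} For small $\beta$, let $\Gamma_\beta$ be the curve $\{B=\beta\}$ near $\Gamma$. For a function $g$ holomorphic near $\Gamma$, let $m_g(\beta)$ be the integral of $g\,\omega$ over the annulus between $\Gamma$ and $\Gamma_\beta$, taken with the sign of $\beta$. The flux $m=m_1$ has a zero of order exactly two at $\beta=0$.

\begin{lemma}
Near $\beta=0$, each $m_g$ is an analytic function of $m$.
\end{lemma}

\begin{proof}
Lemma 1 applies to the series $F$ of Lemma 7, with all identities understood formally in $y$. We have $F_{10}=\frac12+O(y)$ and $F_{00}=by^2+O(y^3)$. Since $dF_{00}\wedge dB=0$, we can write $F_{00}=\chi(B)$, where $\chi$ is a formal series of order two.

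Solve $f(z,\eta)=\lambda$ for $\eta$, as a formal series $\eta=Z(x,y,\lambda)$ in $y$ and $\lambda$. By (2), $Z_{\bar z}=i\Omega$. Hence $Z_\lambda=\sum Z_n\lambda^n$ with $(Z_n)_{\bar z}=0$, so each $Z_n$ is the Taylor series in $y$ of a function holomorphic near $\Gamma$. At $\lambda=F_{00}$ we have $\eta=0$, and therefore
$$
\frac1{F_{10}}=\sum_nZ_n(z)\,\chi(B)^n .
$$
By (2) again, $(dz/F_{10})\wedge dF_{00}=-2\omega$. Using Cauchy's theorem, we obtain an equality of formal series in $\beta$:
$$
m_g'(\beta)=\pm\frac{\chi'(\beta)}2\oint_{\Gamma_\beta}\frac{g\,dz}{F_{10}}=\pm\frac{\chi'(\beta)}2\sum_n\chi(\beta)^n\oint_\Gamma gZ_n\,dz .
$$
So $m_g$ is a formal series in $\chi$. This holds in particular for $m$, which has order two. Hence $m_g$ is a formal series in $m$. In an analytic coordinate $\tilde\beta$ with $m=\pm\tilde\beta^2$, the analytic function $m_g$ is therefore even.
\end{proof}

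We now pass to the whole surface. Call a point \emph{regular} if near it $B-{\rm const}=\pm\sigma^k$, where $\sigma$ is analytic, $d\sigma\ne0$ and $k\ge1$. Call it \emph{singular} otherwise. There are finitely many singular points. Indeed, after cancelling the greatest common divisor of $B_x$ and $B_y$, the form $dB$ has isolated zeros, and elsewhere $B$ is a function of a transversal coordinate.

Let $\mathcal G$ be the union of those components of level sets of $B$ which contain singular points. It is a finite graph whose vertices are the singular points, and $B\ne0$ on it. Every other component of a level set is a closed curve, with a neighbourhood fibred by such curves. So either $M\setminus\mathcal G$ is a finite union of open annuli fibred by level curves, or $\mathcal G=\emptyset$ and $M$ is a torus fibred by them.

Let $A$ be one of these annuli. In the second case let $A$ be the infinite cylinder which covers $M$ and in which the level curves stay closed. Denote the level curves in $A$ by $\gamma_s$, $s_-<s<s_+$. For $g$ holomorphic on $A$, let $m_g(s)$ be the integral of $g\,\omega$ over the region between $\gamma_{s_0}$ and $\gamma_s$, taken with the sign of $s-s_0$, and let $m=m_1$. Let $\mu_s$ be the probability measure on $\gamma_s$ proportional to $dl/|\nabla s|$, where $dl$ is the arclength. Then $m'(s)$ has the sign of $B$, and $m_g'=m'\int g\,d\mu_s$.

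Near every $s$, the function $m_g$ is an analytic function of $m$. This is clear where $B\neq0$, and it is Lemma 8 where $B=0$. These germs form an analytic continuation along the path $m(s)$ in the real line. Such a continuation is single-valued: the germ depends only on the value $m(s)$. Differentiating the germs, we get
$$
m(s)=m(s')\quad\Longrightarrow\quad\int g\,d\mu_s=\int g\,d\mu_{s'} . \eqno(9)
$$

Each end of an annulus $A\subset M\setminus\mathcal G$ is either a puncture at an isolated point of $\mathcal G$, or runs along edges of $\mathcal G$. In the latter case we call it an \emph{edge end}.

\begin{lemma}
If $A$ has an edge end, then $\int_A\omega$ is non-zero and has the same sign as $B$ on this end.
\end{lemma}

\begin{proof}
We may assume that the end is $s\to s_+$ and that $B\to B_+>0$ there. Then $m$ increases on some interval $[s_1,s_+)$. Suppose that $\int_A\omega=m(s_+)-m(s_-)\le0$. Then for every $s>s_1$ there is $s'<s_1$ with $m(s')=m(s)$.

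Map $A$ conformally onto $\{L_-<{\rm Im}\,w<L_+\}/\mathbb Z$, with our end at ${\rm Im}\,w=L_+$. The number $L_+$ is finite, because the end runs along arcs. All the curves $\gamma_{s'}$ lie in a region ${\rm Im}\,w\le L<L_+$. Applying (9) to $g=e^{-2\pi inw}$, $n>0$, we get
$$
\Big|\int e^{-2\pi inw}\,d\mu_s\Big|\le e^{2\pi nL}\qquad(s>s_1).
$$
Let $\mu$ be a weak limit point of $\mu_s$ as $s\to s_+$. It is a probability measure on the circle ${\rm Im}\,w=L_+$, and its Fourier coefficients decay exponentially. So $\mu$ has an analytic density with respect to $|dw|$. In particular, this density is bounded and does not vanish on any arc.

Take an edge $e$ along which the end runs, and a singular point $o$ at which $e$ terminates. Near $o$ write $B-B_+=\xi^k\xi_1$, where $\xi$ is the irreducible factor vanishing on $e$, and $\xi_1$ does not vanish identically on $e$. Near $e$ the measures $\mu_s$ are constant multiples of $dl/|\nabla\sigma|$, where $\sigma=|B-B_+|^{1/k}$. Hence, on the side of $e$ under consideration,
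$$
\mu=\frac{C\,dl}{|\xi_1|^{1/k}\,|\nabla\xi|},\qquad C>0 .
$$
If $\nabla\xi(o)=0$, then $|\nabla\xi|$ is bounded by a multiple of the distance to $o$. Then $\mu$ has infinite mass, which is impossible.

So $\{\xi=0\}$ is a smooth curve through $o$. Since $o$ is singular, $\xi_1(o)=0$, and the density of $\mu$ with respect to $dl$ is unbounded at $o$. On the other hand, the sector of $A$ at $o$ adjacent to $e$ lies on one side of the curve $\{\xi=0\}$. The harmonic function $L_+-{\rm Im}\,w$ is bounded in this sector and vanishes on its sides. Comparing it with a harmonic measure of the half-neighbourhood of $o$ cut out by $\{\xi=0\}$, we see that it is $O(|\xi|)$ near $o$. So $|dw|/dl$ is bounded on $e$ near $o$, and hence so is the density of $\mu$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Suppose that $\mathcal G\ne\emptyset$. Since $M$ is not a sphere, every annulus has at least one edge end. Since $M$ is connected, any two components of $\mathcal G$ which are not points are joined by a chain of annuli with two edge ends. By Lemma 9, $B$ has the same sign on all these components, and every annulus has a flux of this sign. Then $\int_M\omega\neq0$, contrary to exactness.

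Thus $\mathcal G=\emptyset$ and $M$ is a torus. Write $A=\mathbb C/\mathbb Z$ and $M=A/\tau\mathbb Z$, with ${\rm Im}\,\tau>0$, and choose $s$ so that $\gamma_{s+1}=\gamma_s+\tau$. By exactness, $m(s+1)=m(s)$. Applying (9) to $g=e^{2\pi inz}$, we get
$$
(1-e^{2\pi in\tau})\int e^{2\pi inz}\,d\mu_s=0 .
$$
So these moments vanish for all $n\neq0$. Orient $\gamma_s$ so that $\oint_{\gamma_s}dz=1$. Then the measures $\mu_s$ and $dz$ on $\gamma_s$ agree on all Laurent polynomials in $e^{2\pi iz}$. These are dense in $C(\gamma_s)$, by the theorems of Hartogs--Rosenthal and Runge. Hence $\mu_s=dz$.

It follows that $dz$ is real along $\gamma_s$. So $\gamma_s$ is a line $y={\rm const}$, and $B=B(y)$. On this line $\mu_s$ is proportional to $\Lambda\,dx$, and so $\Lambda=\Lambda(y)$. Therefore $\Omega=\Omega(y)$, and by exactness $\Omega=-u'(y)$ with periodic $u$. This is Example 1.
\end{proof}

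\renewcommand{\refname}{\normalfont\selectfont\large {\bf References}}
\end{document}
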